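\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{chunk}[equation]{}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pos}[1]{[\![#1]\!]}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
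\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}

\begin{document}

\title[Extensions between automorphic Galois representations]{Extensions between automorphic Galois representations of equal weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two irreducible $p$-adic Galois representations attached to regular algebraic polarizable cusp forms, of the same weight and with no Hodge--Tate weight in common. We prove that every geometric extension of one by the other splits. This is the vanishing predicted by Bloch and Kato at the edge of the critical strip of a Rankin--Selberg $L$-function. It holds in all ranks and for every prime $p$, with no condition on the residual representations or on the size of the image. It follows that the polarized adjoint Selmer group of an automorphic Galois representation vanishes whenever that representation is irreducible.
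\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a number field $F$ that is CM or totally real. Let $\pi_1$ and $\pi_2$ be regular algebraic, polarizable, cuspidal automorphic representations of $\GL_{n_1}(\mathbb A_F)$ and $\GL_{n_2}(\mathbb A_F)$, in the sense of \cite{BLGGT}, whose $p$-adic Galois representations $V_1$ and $V_2$ have the same weight. Pure motives of equal weight should have no nontrivial extensions, and the conjectures of Bloch and Kato \cite{BK} predict that
\begin{equation}\label{eq:BK}
H^1_f(F,V_1\otimes V_2^\vee)=0\,.
\end{equation}
The analytic counterpart is the nonvanishing of Rankin--Selberg $L$-functions on the edge of the critical strip \cite{Sh}.

For $\pi_1=\pi_2$ this is the adjoint Selmer group, which is accessible to the Taylor--Wiles method. After work of Kisin \cite{Ki}, Allen \cite{Al}, and Newton and Thorne \cite{NT}, its polarized part was shown to vanish by Thorne \cite{Th} when $V_1$ is irreducible over $F(\zeta_{p^\infty})$. The whole group is treated in \cite{AHTW}, when the image is enormous. For $\pi_1\ne\pi_2$ the results in the literature concern small ranks, and most impose conditions on $p$ or on the image. They cover Hecke characters \cite{Ru,Hi}, an elliptic modular form paired with another one \cite{KLZ} or with a Hecke character \cite{BS}, and $\mathrm{GSp}_4\times\GL_2$ \cite{LZ}. Congruences with endoscopic forms have been used in the opposite direction, to construct torsion classes \cite{BDS}. The results in arbitrary rank of \cite{LTXZZ} concern the central value.

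Our main result, Theorem~\ref{th:main}, is that \eqref{eq:BK} holds whenever $V_1$ and $V_2$ are irreducible and share no Hodge--Tate weight at any embedding of $F$. Over a CM field the second condition says that the $L$-value is critical. The first is expected always to hold, and is known often enough to give unconditional statements; see Corollary~\ref{co:examples}. The prime $p$ may be $2$, it may divide the levels, the residual representations may be trivial, and $V_1\otimes V_2^\vee$ may be reducible. The same theorem replaces the hypothesis in \cite{Th} by irreducibility over $F$. In particular it covers the adjoint Selmer groups of all regular algebraic Hilbert cusp forms, at all primes.

A Frobenius element with distinct eigenvalues on $V_1\oplus V_2$ has no invariants on $V_1\otimes V_2^\vee$, so Taylor--Wiles primes do not detect the group in \eqref{eq:BK}. We use them only to produce families. The sum $\pi_1\boxplus\pi_2$ descends to a definite unitary group, where it moves in a smooth family that meets no other. Along the divisor where a level raising condition holds at a further place $\fq$, this family meets one that is new at $\fq$. A nonzero Selmer group forces the new family to have a singularity whose divisor class group is incompatible with the self-duality of automorphic forms.

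That incompatibility is Theorem~\ref{th:parity}, in Section~\ref{se:ca}. The idea of combining self-duality with a class group computation is due to Manning \cite{Ma}. Level raising by comparing norms of oldforms appears in \cite{BG}.

Section~\ref{se:galois} constructs the place $\fq$. Since the image may be small, we first deform $V_1\oplus V_2$ together with its dual Selmer classes; see Proposition~\ref{pr:move}. This is related to the relative deformation theory of \cite{FKP}, and is written in the language of ultraprimes \cite{Sw}. Section~\ref{se:families} shows that the deformation remains automorphic. It builds on the patching argument of Pan \cite{Pan} and of \cite{NT}, and on Chenevier's method of $p$-adic transfer by traces \cite{Ch}; compare also the modularity theorem for close approximations in \cite{Th2}. Section~\ref{se:main} completes the proof.

We use the endoscopic classification for unitary groups \cite{Mok,KMSW,CZ}. The statements assumed in those works are the subject of \cite{AGIKMS,HD}.

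\section{Self-dual modules and divisor class groups}\label{se:ca}

In this section $E$ is a field of characteristic zero and $S=E\pos{s_1,\dots,s_d}$.

\begin{lemma}\label{le:cone}
Let $R=E\pos{z,X,y}/(Xy)$, where $X$ is an $r\times k$ matrix of variables, $y$ is a column of $k$ variables, and $z$ and $X$ together comprise $d-1$ variables. If $k\le r$, then $\dim R=d-1$. If $k=r+1\ge2$, then $R$ is a normal complete intersection of dimension $d$, and the class of the prime divisor $D=V(y)$ is not in $2\Cl(R)$.
\end{lemma}

\begin{proof}
The locus $V(y)$ has dimension $d-1$. Away from it the Jacobian criterion shows that $R$ is regular, of codimension $r$ in the power series ring. This gives the dimension in both cases. Let $k=r+1\ge2$. Then $R$ is a complete intersection, and it is regular outside the locus $Z$ where $y=0$ and $\operatorname{rank}X<r$. As $Z$ has codimension $3$, the ring $R$ is normal.

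Let $Y\subset\mathbb P^r_R$ be defined by $Xw=0$ and $y\wedge w=0$, where $w$ is the column of homogeneous coordinates. Both $Y$ and its divisor $\{y=0\}$ are regular and connected. The map $Y\to\Spec R$ is an isomorphism outside $Z$. The preimage of $Z$ is a proper closed subset of $\{y=0\}$, so it has codimension at least $2$. Hence $\Cl(R)=\operatorname{Pic}(Y)$. The class of $D$ corresponds to $\cO(-1)$, which has degree $-1$ on the lines in the closed fibre $\mathbb P^r_E$.
\end{proof}

\begin{chunk}\label{ch:algebra}
Let $T$ be a complete noetherian local $S$-algebra, with module of continuous differentials $\Omega_{T/S}$. Let $\widetilde T=T\oplus B$ be a commutative $\bbZ/2$-graded ring, finite over its even part $T$, such that $S\to T/B^2$ is bijective. A minimal generating set $y_1,\dots,y_k$ of $B$ gives a presentation
\[
B/B^3=S^k/K\qquad\text{with } K\subseteq\fm_SS^k\,.
\]
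Fix $u\in\fm_T$, with image $u_0$ in $S$. Let $M$ be a $T$-module that is finite free over $S$, with a perfect symmetric $S$-bilinear pairing for which $T$ is self-adjoint.
\end{chunk}

\begin{theorem}\label{th:parity}
In the situation of \ref{ch:algebra}, let $r\ge0$ be an integer and assume:
\begin{enumerate}[\quad\rm(1)]
\item There is an $m\in M$ with $B^2m=0$ and $\langle m,m\rangle\in u_0S^\times$, such that a power of $u$ kills $M/Sm$.
\item At each prime of $T$ where $\Omega_{T/S}$ vanishes, the fibre of $M$ has dimension $\le1$.
\item There are $r$ vectors $(X_{i1},\dots,X_{ik})$ in $K$ such that $u_0$ and the $X_{ij}$ are linearly independent in $\fm_S/\fm_S^2$.
\item Either $k\le r$, or $k=r+1$ and $u\nu=0$ for some $\nu\in B\smallsetminus\fm_TB$.
\end{enumerate}
Then $r=0$.
\end{theorem}

\begin{proof}
The map $S\pos{y}\to\widetilde T$ is a graded surjection. After changing the $X_{ij}$ by even elements of $(y)^2$, its kernel contains the entries of $Xy$. Lift $u$ to an even element. By (3), the ring $R=S\pos y/(u,Xy)$ has the form in Lemma~\ref{le:cone}. Its even part $A$ surjects onto $T/uT$.

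Since $Tm=Sm$, the orthogonal complement $M'$ of $m$ is a $T$-module. At a height one prime of $S$ the element $\langle m,m\rangle$ has valuation at most $1$, so there $m$ is part of a basis of $M$. After localizing at any such prime, the pairing therefore gives $T$-linear isomorphisms
\begin{equation}\label{eq:congruence}
\Hom_S(M',S)/M'\cong M/(M'\oplus Sm)\cong S/u_0S=T/(B^2,u)\,.
\end{equation}
In particular $M'\ne0$. It is torsion-free over $S$, so its associated primes have dimension $d$. By (1) it is killed by a power of $u$. Thus $\dim T/uT\ge d$, and Lemma~\ref{le:cone} and (4) give $k=r+1$.

Suppose $r\ge1$. Then $A$ is a normal domain of dimension $d$, so $T/uT=A$. The element $\nu$ has a nonzero linear term, so $\nu^2\ne0$ in $A$. As $u\nu^2=0$, the localization of $T$ at the prime $uT$ is the field of fractions of $A$. Hence $M'$ is a torsion-free $A$-module, and $A$ is a finite extension of $S$. This extension is generically \'etale, so $\Omega_{T/S}$ vanishes at $uT$. By (2), the $A$-module $M'$ has rank one.

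Let $K_A$ be the class of $\Hom_S(A,S)$ and $D_A$ the image of $D$ in $\Spec A$. Then \eqref{eq:congruence} reads
\[
K_A-[M']=[M']+D_A\qquad\text{in }\Cl(A)\,.
\]
The double cover $\Spec R\to\Spec A$ is ramified exactly along $D$, and $R$ is Gorenstein. So $D_A$ pulls back to $2D$, and $K_A$ pulls back to $-D$. We get $3D\in2\Cl(R)$, contrary to Lemma~\ref{le:cone}.
\end{proof}

\section{Ultraprimes and deformations of Selmer classes}\label{se:galois}

Until Theorem~\ref{th:main}, the field $F$ is an imaginary CM field with maximal totally real subfield $F^+$. We write $c$ for a complex conjugation and $\epsilon$ for the cyclotomic character, and fix an isomorphism $\overline\bbQ_p\cong\mathbb C$. The coefficient field $E$ is a finite extension of $\bbQ_p$, with ring of integers $\cO$. We enlarge it finitely many times without comment.

\subsection*{Automorphic Galois representations}
A \emph{parameter} of rank $n$ is an isobaric sum $\phi$ of conjugate self-dual cuspidal representations over $F$ that has the infinitesimal character of an algebraic representation of $\GL_n$. We apply \cite[Theorem~2.1.1]{BLGGT} and \cite{BC2,Ca1,Ca2} to twists of its summands. They show that $\phi$ is tempered, and has a semisimple Galois representation $\rho_\phi$ with the following properties. It is de Rham with distinct Hodge--Tate weights, pure of weight $n-1$, and compatible with the local Langlands correspondence at every finite place. Moreover $\rho_\phi^c\cong\rho_\phi^\vee\epsilon^{1-n}$, by a symmetric pairing on each summand. By purity, $\ad\rho_\phi$ satisfies $H^1_f=H^1_g$ at places above $p$, and $H^1_f=H^1$ at other finite places; see \cite[\S1]{NT}.

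A matrix will be called \emph{regular} if its eigenvalues are distinct.

\begin{lemma}\label{le:regular}
The group $\rho_\phi(G_{F(\zeta_{p^\infty})})$ contains a regular matrix.
\end{lemma}

\begin{proof}
Let $Z\supseteq Z_\infty$ be the identity components of the Zariski closures of the images of $G_F$ and $G_{F(\zeta_{p^\infty})}$. The Hodge--Tate cocharacters factor through $Z$, so a maximal torus of $Z$ has $n$ distinct weights. Suppose that two of them agree on its intersection with $Z_\infty$. Their ratio extends to a character of $Z/Z_\infty$. On an open subgroup of $G_F$ this is a Hodge--Tate character factoring through $\epsilon$, so we may take it to be an integer power of $\epsilon$. It has weight zero, so it is trivial, which is a contradiction. Thus the regular matrices form a nonempty open subset of $Z_\infty$.
\end{proof}

\begin{chunk}\label{ch:setup}
Fix a parameter $\Pi=\Pi_1\boxplus\Pi_2$, with cuspidal summands of ranks $n_1$ and $n_2$. Put $n=n_1+n_2$ and $\rho=\rho_\Pi=\rho_1\oplus\rho_2$. We assume that $\rho_1$ and $\rho_2$ are absolutely irreducible on $G_{F(\zeta_{p^\infty})}$. We also assume the following, which Lemma~\ref{le:base-change} will arrange.
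\begin{itemize}
\end{itemize}
The extension $F/F^+$ is unramified at all finite places, and $\Pi$ has Iwahori-fixed vectors everywhere. There is a finite set $\Sigma_0$ of places of $F^+$, all split in $F$, that contains the places above $p$, the places where $\Pi$ ramifies, and a place $v_0\nmid p$ where it does not.

Let $L=\GL_{n_1}\times\GL_{n_2}$, and let $\widetilde L$ be the corresponding subgroup of the group $\mathcal G_n$ of \cite[\S2.1]{CHT}. Extend $\rho$ to a homomorphism $G_{F^+}\to\widetilde L(\cO)$. Then $\ad\rho=\fl\oplus\fu$, where $\fl$ consists of the diagonal blocks, and $\fu$ is self-dual and induced from $W=\Hom(\rho_2,\rho_1)$. Thorne's theorem \cite[Theorem~A]{Th}, recalled in the introduction, gives
\begin{equation}\label{eq:thorne}
H^1_f(F^+,\fl)=0\,.
\end{equation}
The Hodge--Tate weights of $W$ are nonzero and change sign under $c$. So the terms at $p$ and at infinity cancel in the Greenberg--Wiles formula for $W$. The global invariants of $W$ and $W^\vee(1)$ vanish, and hence
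\begin{equation}\label{eq:r}
r:=\dim H^1_f(F,W)=\dim H^1_f(F^+,\fu)=\dim H^1_f(F^+,\fu(1))\,.
\end{equation}
Our goal is to prove that $r=0$. Fix integral cocycles $\xi=(\xi_1,\dots,\xi_r)$, divisible by $p$, that represent a basis of the last group.
\end{chunk}

\subsection*{Ultraprimes}
Fix a nonprincipal ultrafilter on the positive integers $N$. Limits over $N$, ultraproducts $\prod^*$, and the phrase ``almost all $N$'' refer to it. An \emph{ultraprime} is a sequence $v=(v_N)$ of finite places of $F^+$, up to equality for almost all $N$. A place is a constant ultraprime.

Let $\Gamma$ and $\Gamma_F$ be the ultrapowers of $G_{F^+}$ and $G_F$. For each ultraprime choose a decomposition group $\Gamma_v\subset\Gamma$, an arithmetic Frobenius $\Frob_v$, and an inertia element $\tau_v$ lifting a generator of tame inertia. For a sequence $\Sigma$ of finite sets containing $\Sigma_0$, put $\Gamma_\Sigma=\prod^*G_{F^+,\Sigma_N}$. This applies in particular to a finite set of ultraprimes.

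All homomorphisms and cochains on these groups are required to have the form $(g_N)\mapsto\lim f_N(g_N)$, with the $f_N$ continuous and valued in one compact set. Modulo a power of $p$, such a representation is given by Galois representations for almost all $N$. Let $\Gamma_\infty$ be the kernel of $\epsilon\colon\Gamma_F\to\bbZ_p^\times$.

\begin{chunk}\label{ch:chebotarev}
Given a sequence $\Sigma$ and $\sigma\in\Gamma_F$, there is an ultraprime $v$, split in $F$, such that every representation of $\Gamma_\Sigma$ over $\cO$ takes the same value on $\Frob_v$ and on $\sigma$. To see this, apply Chebotarev's theorem at stage $N$ to the compositum of all extensions of degree $\le N$ unramified outside $\Sigma_N$. The place $v_N$ can be chosen outside any given finite set. We say that $v$ \emph{realizes} $\sigma$.
\end{chunk}

\begin{chunk}\label{ch:duality}
Let $\Sigma$ be a finite set of ultraprimes. The residual constituents of all our representations come from $G_{F^+,\Sigma_0}$, so their cohomology on $G_{F,\Sigma_N}$ has bounded order. Hence the lifts of such a residual representation factor through one topologically finitely generated profinite quotient of $\Gamma_\Sigma$. Also, cohomology with coefficients in an $E$-vector space $V$ is finite dimensional, and Poitou--Tate duality passes to the limit. One applies it over $F$ and takes invariants under $c$, so $p=2$ is allowed.

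For $\Sigma'\subseteq\Sigma$, write $H^i_{\Sigma'}(\Gamma_\Sigma,V)$ for the cohomology of the mapping fibre of restriction to the $\Gamma_v$ with $v\in\Sigma'$. Duality says that cup product gives perfect pairings
\[
H^i_{\Sigma'}(\Gamma_\Sigma,V)\times H^{3-i}_{\Sigma\smallsetminus\Sigma'}(\Gamma_\Sigma,V^\vee(1))\longrightarrow E\,.
\]
Let $\Sigma=\Sigma'\sqcup Q$, and let $\Sha_Q(\Gamma_\Sigma,V^\vee(1))$ be the space of classes in $H^1$ that are trivial at every $v\in Q$. The long exact sequences give:
\begin{enumerate}[\quad(a)]
\item This space is dual to the kernel of $H^2_{\Sigma'}(\Gamma_\Sigma,V)\to\bigoplus_{v\in Q}H^2(\Gamma_v,V)$.
\item If it is zero and $v\in\Sigma'$, then $H^1_{\Sigma'\smallsetminus\{v\}}(\Gamma_\Sigma,V)\to H^1(\Gamma_v,V)$ is surjective.
\end{enumerate}
\end{chunk}

\subsection*{Points}
We deform the pair $\varrho=(\rho,\xi)$, viewed as a homomorphism to $\fu^r\rtimes(\widetilde L\times\GL_1)$ with last component $\epsilon$. Its image modulo $H=\fu^r\rtimes L$ is kept fixed. For such a deformation $\varrho_x=(\rho_x,\xi_x)$, the Lie algebra of $H$ is an extension
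\begin{equation}\label{eq:h}
0\longrightarrow\fu_x(1)^r\longrightarrow\fh_x\longrightarrow\fl_x\longrightarrow0\,.
\end{equation}

An ultraprime $v$ is \emph{Taylor--Wiles} for $\rho_x$ if it splits in $F$, its norm tends to $1$ in $\bbZ_p$, and $\rho_x(\Frob_v)$ is regular. Then $\Gamma_v$ acts through the commuting elements $\Frob_v$ and $\tau_v$. The centralizer of $\varrho_x(\Frob_v)$ in $H$ is a maximal torus, so on $\Gamma_v$ the homomorphism $\varrho_x$ is conjugate to a sum of characters $\chi_{v,1},\dots,\chi_{v,n}$. We fix their order. The same description holds for deformations to artinian $E$-algebras, which are therefore unobstructed on $\Gamma_v$. Note that $H^*(\Gamma_v,\fu_x)=0$.

\begin{definition}\label{de:point}
A \emph{point} $x$ of \emph{level} $Q$ is a pair $\varrho_x$ over $\cO$, defined on $\Gamma_{\Sigma_0\cup Q}$ and with the same reduction as $\varrho$, such that:
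\begin{enumerate}[\quad(1)]
\item The finite set $Q$ consists of Taylor--Wiles ultraprimes for $\rho_x$.
\item At each place in $\Sigma_0$, the pair $\varrho_x$ is conjugate under $H$ to $\varrho$.
\item The set $\rho_x(\Gamma_\infty)$ spans $\fl$, and the classes of the $\xi_{x,i}$ are linearly independent.
\item One has $\Sel(\fl_x)=0$ and $\dim\Sel(\fu_x)\le r$.
\end{enumerate}
Here $\Sel$ denotes the classes on $\Gamma_{\Sigma_0\cup Q}$ that lie in $H^1_f$ at $\Sigma_0$. For $\fl_x$ we also require the associated first order deformation to leave each $\chi_{v,i}(\tau_v)$ unchanged. The point is \emph{large} if, for some $v\in Q$, the $\chi_{v,i}(\tau_v)$ are multiplicatively independent.
\end{definition}

By Lemma~\ref{le:regular} and \eqref{eq:thorne}, the pair $\varrho$ is a point $x_0$ of empty level.

Let $x$ be a point of level $Q$, put $\Sigma=\Sigma_0\cup Q$, and let $Q'$ be a further finite set of Taylor--Wiles ultraprimes for $\rho_x$. Then $x$ is also a point of level $Q\cup Q'$. Consider lifts of the reduction of $\varrho_x$ on $\Gamma_{\Sigma\cup Q'}$, together with residually trivial elements of $H$ that conjugate them to $\varrho_x$ on $\Gamma_v$, for $v\in\Sigma$. By \ref{ch:duality} these are classified by a complete noetherian local $\cO$-algebra. Let $Y(x,Q')$ be its rigid generic fibre.

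\begin{lemma}\label{le:deformations}
Every element of $Y(x,Q')(E)$ close enough to $x$ is a point of level $Q\cup Q'$. The completed local ring at $x$ is defined, in a regular ring of the same embedding dimension, by at most $\dim\Sha_{Q'}(\Gamma_{\Sigma\cup Q'},\fh_x^\vee(1))$ equations.
\end{lemma}

\begin{proof}
A cocycle is determined by its values on finitely many generators, and being a Selmer cocycle is a closed condition jointly on these values and on the representation. The coboundaries have constant dimension near $x$, since $\fl_x$, $\fu_x$ and $\fu_x(1)$ have no invariants. Thus the conditions in Definition~\ref{de:point} are open.

The obstructions to deforming over artinian $E$-algebras lie in $H^2_\Sigma(\Gamma_{\Sigma\cup Q'},\fh_x)$, as in \cite[\S2.2]{CHT}. They vanish on $\Gamma_v$ for $v\in Q'$. Now apply \ref{ch:duality}(a).
\end{proof}

At a large point the obstructions can be removed. Call $\sigma\in\Gamma_\infty$ regular if $\rho_x(\sigma)$ is regular. A class $b$ with values in $\fh_x^\vee(1)$ is trivial at an ultraprime realizing $\sigma$ precisely when $b(\sigma)$ is orthogonal to the invariants $\fh_x^\sigma$.

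\begin{lemma}\label{le:detect}
Let $x$ be a large point of level $Q$, and $\Sigma\supseteq\Sigma_0\cup Q$ a finite set of ultraprimes. There are finitely many regular $\sigma_j\in\Gamma_\infty$ such that:
\begin{enumerate}[\quad\rm(1)]
\item The spaces $\fh_x^{\sigma_j}$ span $\fh_x$.
\item A class $b\in H^1(\Gamma_\Sigma,\fh_x^\vee(1))$ with $b(\sigma_j)\perp\fh_x^{\sigma_j}$ for all $j$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
By finite dimensionality it suffices to prove both statements using all regular $\sigma$. After conjugating, the Zariski closure of $\varrho_x(\Gamma_\infty)$ contains the diagonal torus $T_0$ of $L$. Let $Z_0\subset T_0$ consist of the scalars in $\GL_{n_1}$. It acts with weight $0$ on $\fl$ and weights $\pm1$ on $\fu$.

(1) Each component of the Zariski closure of $\rho_x(\Gamma_\infty)$ contains a coset of $T_0$ consisting of monomial matrices, and each such coset contains regular matrices. So the regular $\rho_x(\sigma)$ are Zariski dense, and they span $\fl$. Let $\fh'$ be the span of the $\fh_x^\sigma$. It is stable under $\Gamma_F$, hence under $Z_0$, and it surjects onto $\fl$. Thus it contains $\fl$, and therefore contains $[\fl,\xi_x(\gamma)]$ for all $\gamma\in\Gamma_F$.

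Let $\xi^+$ be the upper right block of $\xi_x$. The left $M_{n_1}(E)$-module generated by its values lies in $\fh'$. By the cocycle relation it is also a right $M_{n_2}(E)$-module, so it is $W\otimes J$ for some $J\subseteq E^r$. The components of $\xi^+$ are linearly independent by Shapiro's lemma, so $J=E^r$. The same holds for the other block, and $\fh'=\fh_x$.

(2) Let $Z$ be the Zariski closure of the image of $\Gamma_F$ in $H\rtimes\GL_1$, the last component being $\epsilon$. A maximal torus of $Z$ containing $T_0$ surjects onto $\GL_1$, so it is $T_0\times\GL_1$. The weights of $Z_0\times\GL_1$ on $\fh_x^\vee(1)$ are among $(0,1)$ and $(\pm1,0)$. On the unipotent radical of $Z$, which lies in $\fu_x(1)^r$, they are among $(\pm1,1)$. Consequently $H^0(Z,\fh_x^\vee(1))=0$. By the Hochschild--Serre sequence the algebraic cohomology group $H^1(Z,\fh_x^\vee(1))$ is also zero.

Let $Z'\supseteq Z'_\infty$ be the Zariski closures of the images of $\Gamma_F$ and $\Gamma_\infty$ in $\fh_x^\vee(1)\rtimes Z$ under $(b,\varrho_x)$. The orthogonality condition is closed on the regular locus, so it holds on the regular elements of $Z'_\infty$. By (1), we get $Z'_\infty\cap\fh_x^\vee(1)=0$. Since $Z'/Z'_\infty$ is commutative, $Z'\cap\fh_x^\vee(1)$ is fixed by $Z$, and so is zero. Thus $b$ comes from an algebraic cocycle on $Z$. It is therefore trivial on $\Gamma_F$, and hence on $\Gamma$.
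\end{proof}

\subsection*{A level raising place}
Call a property of points \emph{stable} if, whenever it holds for $x$, it holds for every $Q'$ on a neighbourhood of $x$ in $Y(x,Q')(E)$. In the next result it matters that $\fq$ is a place, rather than an ultraprime. This is what will keep the modules of automorphic forms finitely generated.

\begin{proposition}\label{pr:move}
Fix a stable property that holds for $x_0$. There are a point $x$ with this property, of some level $Q$, a subset $Q'\subseteq Q$, and a place $\fq\notin\Sigma_0\cup Q$ split in $F$, of norm $q$, such that:
\begin{enumerate}[\quad\rm(1)]
\item The matrix $\rho_x(\Frob_\fq)$ is regular. Exactly one ratio $\alpha/\beta$ of its eigenvalues is equal to $q$, and $\alpha$, $\beta$ belong to the first and second block, respectively.
\item The cocycle $\xi_x$ vanishes on $\Gamma_\fq$.
\item One has $\Sha_{Q'}(\Gamma_{\Sigma_0\cup Q\cup\{\fq\}},\fh_x^\vee(1))=0$.
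\end{enumerate}
\end{proposition}

\begin{proof}
Choose distinct split places $\fq_m\notin\Sigma_0$ with $\Frob_{\fq_m}\to1$ in $G_{F^+,\Sigma_0}$. Their norms $q_m$ tend to $1$. The Taylor--Wiles ultraprimes below are chosen to avoid $\fq_1,\dots,\fq_N$ at stage $N$. On each deformation space, let $g_m(y)$ be the $H$-component of $\varrho_y(\Frob_{\fq_m})$. As deformation rings are compact, the maps $g_m$ converge along a subsequence to a map $g_\infty$.

\emph{Step 1: a large point.} Let $Q_1$ consist of $a$ ultraprimes realizing the regular element of Lemma~\ref{le:regular}. Let $s=(\chi_{v,i}(\tau_v))$ be the resulting map from a neighbourhood of $x_0$ in $Y(x_0,Q_1)$ to affine $na$-space. Put $h=\dim H^1(G_{F^+,\Sigma_0},\fh_{x_0}^\vee(1))$, and let $h'$ be the dimension of the kernel of $ds$ at $x_0$. By duality the cokernel of $ds$ has dimension at most $h$. By Lemma~\ref{le:deformations} there are at most $h$ equations.

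The locus $g_\infty=1$ therefore has a reduced irreducible component through $x_0$ of dimension at least $h'+na-2h-\dim H$. After enlarging $E$, its smooth $E$-points accumulate at $x_0$. At those close to $x_0$, the rank of $ds$ on this component is at least $na-2h-\dim H$. For $a>2h+\dim H$ this exceeds $(n-1)a$. So for some $v\in Q_1$ the map $(\chi_{v,i}(\tau_v))_i$ is a submersion there, and its image contains an open set. We obtain a large point $x_1$ that has the given property and satisfies $g_\infty(x_1)=1$.

\emph{Step 2: prescribing a Frobenius element.} Take elements $\sigma_j$ as in Lemma~\ref{le:detect} for $x_1$ and $\Sigma=\Sigma_0\cup Q_1$. Put $\tau=(\tau_{\fq_1}\cdots\tau_{\fq_N})_N$. Let $Q_2$ consist of ultraprimes realizing the $\sigma_j$ and the $\tau\sigma_j$, relative to the sets $\Sigma_N\cup\{\fq_1,\dots,\fq_N\}$. We claim that
\[
\Sha_{Q_2}(\Gamma_{\Sigma\cup Q_2\cup\{\fq_*\}},\fh_{x_1}^\vee(1))=0
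\]
for every ultraprime $\fq_*=(\fq_{m(N)})$ with $m(N)\le N$. A class $b$ in this group is unramified at $Q_2$. Hence $b(\tau_{\fq_*})=b(\tau\sigma_j)-b(\sigma_j)$ is orthogonal to $\fh_{x_1}^{\sigma_j}$ for every $j$. By the first part of Lemma~\ref{le:detect} the class is unramified at $\fq_*$, and by the second it is zero.

In particular $Y(x_1,Q_2)$ is smooth at $x_1$. Pass to a further subsequence so that $g_\infty$ is defined on it. By a diagonal argument, $g_\infty$ is evaluation at $\Frob_{\fq_*}$ for some $\fq_*$ as above. The group $\Gamma_{\fq_*}$ acts trivially on $\fh_{x_1}$, and by \ref{ch:duality}(b) all its unramified classes come from tangent vectors. So $g_\infty$ is a submersion at $x_1$.

Choose distinct integers $a_1,\dots,a_n$ such that $a_i-a_j=1$ for exactly one pair $(i,j)$, and $i\le n_1<j$ for that pair. The matrices $\operatorname{diag}(q_m^{a_1},\dots,q_m^{a_n})$ tend to $1$. By the implicit function theorem, for large $m$ in the subsequence they are values of $g_m$ at points that tend to $x_1$. Let $x$ be one of these points that has the given property, and put $\fq=\fq_m$. Then (1) and (2) hold.

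\emph{Step 3.} The point $x$ is large, because the restrictions at $Q_1$ were kept fixed. So Lemma~\ref{le:detect} provides a set $Q'$ satisfying (3), with $Q=Q_1\cup Q_2\cup Q'$.
\end{proof}

\begin{corollary}\label{co:generic}
With this notation put $\Sigma=\Sigma_0\cup(Q\smallsetminus Q')\cup\{\fq\}$, and compute cohomology on $\Gamma_{\Sigma\cup Q'}$.
\begin{enumerate}[\quad\rm(1)]
\item If $b_1,\dots,b_k\in H^1(\fu_x)$ are linearly independent, then so are the $rk$ linear forms $\theta\mapsto\langle\theta\cup b_j,\xi_{x,i}\rangle$ on $H^1_\Sigma(\fl_x)$.
\item Every class in $H^1(\Gamma_\fq,\fl_x)$ extends to a global class that is trivial at $\Sigma_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The modules $\fu_x$ and $\fu_x(1)$ have no cohomology at $Q'$. So the pairing is defined, and equals $\pm\langle\theta\cup\xi_{x,i},b_j\rangle$. For the same reason \ref{ch:duality}(a) shows that $H^2_\Sigma(\fu_x(1))^r\to H^2_\Sigma(\fh_x)$ is zero. The connecting map $\theta\mapsto\pm(\theta\cup\xi_{x,i})_i$ of \eqref{eq:h} is thus surjective, and its target is dual to $H^1(\fu_x)^r$. This proves (1). Part (2) follows from \ref{ch:duality}(b), since \eqref{eq:h} splits at $\fq$.
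\end{proof}

\section{Endoscopic families}\label{se:families}

\subsection*{Automorphic forms}
Let $G_m$ be the unitary group of the form $\sum_{i\le m}z_i\overline z_i$, and put $G=G_n$. At inert places we always use the level $G_m(\cO_{F^+_v})$. At split places we identify $G_m$ with $\GL_m$.

Here is the form of the classification that we need; see \cite[Theorems~2.1 and 2.6]{CZ}. The discrete spectrum of the unitary group of a hermitian space is a sum of near equivalence classes, indexed by Arthur parameters. Let $\phi$ be a generic one, such as a parameter in our sense. Its class is the multiplicity-free sum of those $\otimes\pi_v$, with $\pi_v$ in the local $L$-packets, whose local characters have trivial product on the component group of $\phi$. The condition is automatic when $\phi$ is cuspidal.

\begin{lemma}\label{le:base-change}
After a solvable totally real base change that preserves irreducibility over $F(\zeta_{p^\infty})$, the assumptions of \ref{ch:setup} hold, as well as the following.
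\begin{enumerate}[\quad\rm(1)]
\item One has $[F^+:\bbQ]>2$, and the quadratic character of $F/F^+$ extends to an everywhere unramified unitary Hecke character $\mu$ of $F$.
\item For $m\le n$ and suitable Whittaker data, the spherical representations of $G_m$ at all inert places have trivial character.
\item The archimedean characters of $\Pi$ on $G$ have trivial product.
\end{enumerate}
\end{lemma}

\begin{proof}
The assumptions of \ref{ch:setup} and (1) are arranged by prescribing finitely many completions \cite[Lemma~4.1.2]{CHT}. To preserve the image of $(\rho,\epsilon)$, we require enough further places to split. Now fix Whittaker data. Outside a finite set of inert places, they and the inner twists are unramified and compatible with the level.

Make one more base change, to $F^+(\sqrt a)$. Take $a$ totally positive and generating a prime ideal outside $\Sigma_0$. By congruence conditions on $a$ we make this extension unramified above $2$, and locally equal to $F$ at the exceptional places. Its only ramified place $(a)$ splits in $F$, since $F$ lies in the narrow Hilbert class field. With the data pulled back, (2) holds. The real places now come in pairs with identical data, which gives (3).
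\end{proof}

At $v\in\Sigma_0$ we take as level the pro-unipotent Iwahori subgroup, together with a nondegenerate character of the upper unipotent group over the residue field. This character occurs once in an irreducible representation of $\GL_m(F^+_v)$ that is generic of depth zero, and does not occur in any other. Indeed, by heredity of Whittaker models over finite fields it occurs once in a representation induced from depth zero supercuspidals, and by \cite[\S6]{SZ} it occurs in the generic constituent. All arithmetic groups below are torsion-free, since $\Sigma_0$ contains places of two residue characteristics.

\begin{chunk}\label{ch:families}
A \emph{type} $\kappa$ is a partition of the infinitesimal character of $\Pi$ into blocks, the $j$th having the same size $m_j$ at every real place. A parameter with this infinitesimal character has a type, given by its cuspidal summands. Write $\kappa_0$ for the type of $\Pi$, and $G$ for the type with one block.

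Take the $\cO$-module of algebraic modular forms on $\prod G_{m_j}$ with the weights prescribed by $\kappa$, with the levels above, and with arbitrary level at the split places outside $\Sigma_0$. At those places twist the $j$th factor by $\mu^{n-m_j}$, and apply normalized parabolic induction to $\GL_n$. The twist and the modulus character combine to an algebraic character, so this makes sense over $\cO$. Call the result $\cM^\kappa$.

Base change from $G_m$ is compatible with local transfer at split places \cite[Corollaire~5.3]{La}, so the condition at $\Sigma_0$ excludes nongeneric parameters. Thus
\[
\cM^\kappa\otimes\overline\bbQ_p=\bigoplus_\phi m_\kappa(\phi)\,\pi_\phi\,.
\]
Here $\phi$ runs over the parameters with the infinitesimal character of $\Pi$ that are tame at $\Sigma_0$ and unramified at inert places, and $\pi_\phi$ is the component at the split places outside $\Sigma_0$. The number $m_\kappa(\phi)\in\{0,1\}$ depends only on the type of $\phi$. It is $0$ unless that type refines $\kappa$, and it is $1$ when that type is $\kappa$. By Lemma~\ref{le:base-change}, $m_G(\Pi)=1$.

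Let $G'$ be obtained from $G$ by changing the signature to $(n-1,1)$ at two real places. Its locally symmetric spaces are compact. Consider their cohomology, with the coefficients and levels used for $\cM^G$. A generic parameter $\phi$ contributes $m'(\phi)$ copies of $\pi_\phi$, all in the middle degree, and $m'(\phi)$ depends only on the type. The characters of the $n$ discrete series of $\mathrm U(n-1,1)$ are obtained from that of the compact form by changing one of $n$ signs. So $m'(\phi)=n^2$ for cuspidal $\phi$, while $m'(\Pi)=n_1^2+n_2^2$. By triangularity there are integers $c_\kappa$ with
\begin{equation}\label{eq:identity}
m'=\sum_\kappa c_\kappa m_\kappa\,,\qquad c_G=n^2\,,\qquad c_{\kappa_0}=-2n_1n_2\,.
\end{equation}
\end{chunk}

\subsection*{Patching}
For a split place $v\notin\Sigma_0$, let $\Delta_v$ be the largest $p$-group quotient of the diagonal torus over the residue field. Let $I_v^1$ be the kernel of the map from the Iwahori subgroup to $\Delta_v$. The Bernstein elements in the Hecke algebra of $I_v^1$ give commuting characters $\chi_{v,i}$ of the Weil group \cite[\S2.2]{ACC}. We normalize them so that $\prod_i(X-\chi_{v,i}(\gamma))$ acts on $\pi_\phi$ as the characteristic polynomial of $\rho_\phi(\gamma)$. At Iwahori level the elements $\alpha_i=\chi_{v,i}(\Frob_v)$ generate a ring $A_v$ of Laurent polynomials. Its $\mathfrak S_n$-invariants form the centre, which we identify with the spherical Hecke algebra.

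Let $Q$ be the level of a point and put $d=n|Q|$. Let $\mathbf T_N$ be the abstract algebra generated by the spherical Hecke operators at split places outside $\Sigma_0\cup Q_N$ and the values of the $\chi_{v,i}$ for $v\in Q_N$. Put $\cT=\prod^*\mathbf T_N$. The elements $\chi_{v,i}(\tau_v)-1$ make it an algebra over $\Lambda_Q=\cO\pos{s_1,\dots,s_d}$. A point $x$ gives a homomorphism $x\colon\cT\to\cO$, by means of characteristic polynomials and the characters $\chi_{v,i}$. Two such homomorphisms are \emph{close} if they are congruent modulo a high power of $p$.

By a \emph{family} we mean one of the $\cM^\kappa$, or $\cM^G$ with Iwahori level at a fixed split place outside $\Sigma_0\cup Q$, or the cohomology of $G'$ shifted so that its middle degree is $0$. Take level $I_v^1$ at $Q_N$ and hyperspecial level at the remaining places. Each family gives a bounded complex $C_N$ of finite free $\cO[\Delta_N]$-modules, where $\Delta_N=\prod_{v\in Q_N}\Delta_v$, on which $\mathbf T_N$ acts up to homotopy. For a complete noetherian local $\Lambda_Q$-algebra $\Lambda$ with finite residue field, put
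\[
C_\Lambda=\varprojlim_j\ {\prod}^*\ C_N\otimes_{\Lambda_Q}\Lambda/\fm_\Lambda^j\,.
\]
Its terms are topologically free. Define an algebra $\cE_\Lambda$ in the same way from the graded endomorphisms of $C_N$. We take homotopies in $\cE_\Lambda$, and give it the limit of the supertraces. An element has \emph{finite rank} if it factors through a finite free $\Lambda$-module, by maps defined in the same way. We write $C_x$ and $\cE_x$ when $\Lambda=\cO$, via $x$.

A homomorphism $x\colon\cT\to\cO$ is \emph{controlled} if there is a $t\in\cT$ with $x(t)\ne0$ that acts on $C_x$, for every family, as a chain map homotopic to
\begin{equation}\label{eq:control}
f+p\,x(t)\,g\,,\qquad\text{with $f,g\in\cE_x$, and $f$ of finite rank and zero outside degree $0$.}
\end{equation}
Let $\mult_x(\cM^\kappa)$ be the dimension of the generalized eigenspace of $x$ in $\cM^\kappa_x[1/p]$.

\begin{lemma}\label{le:control}
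The point $x_0$ is controlled. A homomorphism close enough to a controlled one is controlled. Adding Taylor--Wiles ultraprimes to the level of a point preserves control and all the $\mult_x(\cM^\kappa)$.
\end{lemma}

\begin{proof}
At empty level all complexes have finite rank, and $x_0$ occurs in their rational cohomology only in degree $0$. Take a Hecke operator that kills the other degrees but not $x_0$, and multiply it by a power of $p$. For the second assertion, note that \eqref{eq:control} depends only on $C_x$ modulo $p\,x(t)$.

For the third we follow \cite[\S3]{NT}. Adding $v$ replaces $C_x$ by the complex with Iwahori level at $v$. As the norm of $v$ tends to $1$, the Iwahori--Hecke algebra acts through $A_v\rtimes\mathfrak S_n$. The element $\mathbf 1=\sum_{w\in\mathfrak S_n}w$ acts as corestriction to the old level followed by restriction. After inverting the discriminant, $A_v$ is Galois over its invariants. So a power $\delta$ of the discriminant can be written as $\sum a_i\mathbf 1b_i$, with $a_i,b_i\in A_v$. Since $x(\delta)\ne0$, the element $\delta t^k$ satisfies \eqref{eq:control} for large $k$. The same identity shows that, after inverting $\delta$, each new module is obtained from the old by extending scalars from the invariants to $A_v$. This extension is \'etale at $x$, so the multiplicities are unchanged.
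\end{proof}

\begin{lemma}\label{le:riesz}
Let $x$ be a controlled point.
\begin{enumerate}[\quad\rm(1)]
\item Let $\cM$ be a family other than that of $G'$. Put $\Lambda=\cO\pos{w_1,\dots,w_d}$, with $s_i=x(s_i)+p^aw_i$ and $a$ large. There is an idempotent on $\cM_\Lambda[1/p]$, a limit of elements of $\cT[1/p]$, whose image is finite free over $\Lambda[1/p]$. The fibre of this image at $w=0$ is the generalized eigenspace of $x$. For $x'$ close enough to $x$, the corresponding fibre contains the generalized eigenspace of $x'$.
\item For $x'$ close enough to $x$, one has $\sum_\kappa c_\kappa\mult_{x'}(\cM^\kappa)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work on the direct sum of the finitely many families involved. Let $\tau=f'+g'$ be the chain map \eqref{eq:control} divided by $x(t)$, so that $f'$ has finite rank and $\|g'\|<1$. The series
\[
D(z)=\det\bigl(1-z(1-zg')^{-1}f'\bigr)\quad\text{and}\quad D(z)(1-z\tau)^{-1}
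\]
converge for $|z|\le1$, and $D(0)=1$. The proof of \cite[Proposition~12]{Se} now gives an idempotent $e$, a limit of polynomials in $\tau$, such that $1-\tau$ is nilpotent on its image and invertible on its kernel. As $1-\tau$ is invertible modulo operators of finite rank, $e$ has finite rank. It vanishes outside degree $0$, so its image is a $\cT$-stable summand of the cohomology in degree $0$.

(1) Multiplying $e$ by an element of $\cT[1/p]$ gives the projector $e_x$ onto the generalized eigenspace of $x$. Choose $\tau'\in\cT[1/p]$ very close to $e_x$, with $x(\tau')=1$. The latter is possible because we may include the one-dimensional module $x$ in the direct sum. Choosing bases identifies $\cM_\Lambda$ with $\cM_x\widehat\otimes\Lambda$, and each element of $\cT$ is then constant modulo $p^a$. So for large $a$ the operator $\tau'$ preserves the lattice $(e_x\cM_x\oplus(1-e_x)\cM_x)\widehat\otimes\Lambda$, and is congruent on it to $e_x$ modulo $p$. The limit of the $\tau'^{\,p^k}$ is the required idempotent. The last assertion holds as soon as $x'(\tau')$ is a unit.

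(2) Let $w$ be an ultraprime realizing $\Frob_{v_0}$. Choose $w_N$ so that each of the finitely many automorphic representations of $G'$ contributing at stage $N$ is compatible at $w_N$ with its Arthur parameter. Let $t_0=\prod_{i\ne j}(\alpha_i-q_w\alpha_j)$, a spherical Hecke operator at $w$, where $q_w$ is the norm. It kills the nongeneric parameters. Since $\Pi_{v_0}$ is tempered, $x(t_0)\ne0$. Take $x'$ controlled with $x'(t_0)\ne0$, and form $e$ for $x'$.

For $t'\in\cT$, the supertrace of $t_0t'$ on the family of $G'$ equals $\sum c_\kappa\tr(t_0t'\mid\cM^\kappa)$. Indeed, at stage $N$ this can be checked at each character of $\Delta_N$, where it follows from \eqref{eq:identity}. The supertrace is bounded and homotopy invariant, so the identity persists for $t_0t'e$. It then concerns traces on finite dimensional $\cT$-modules. By linear independence of characters, $\sum c_\kappa\mult_{x'}(\cM^\kappa)$ is the multiplicity of $x'$ in the module obtained from $G'$, and so is nonnegative.
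\end{proof}

\subsection*{Galois representations over Hecke algebras}
Let $x$ be a controlled point, and let $S$ be the completion of $\Lambda_Q[1/p]$ at $x$. It is a power series ring over $E$ in $d$ variables, and is also the completion of $\Lambda[1/p]$ at $w=0$.

\begin{chunk}\label{ch:gma}
Consider $\cM^G$, possibly with Iwahori level at a place $\fq$ where $\rho_x(\Frob_\fq)$ is regular. In that case adjoin $A_\fq$ to the Hecke algebra, and extend $x$ by ordering the eigenvalues. Suppose that $x$ occurs in this family. Let $\bbT_N$ be the Hecke algebra acting at stage $N$, localized at the reduction of $x$.

The parameters that occur give a representation of $G_F$ in a product of matrix algebras. Take the algebra generated by its image and its characteristic polynomials, and extend scalars to $\bbT_N$. Call the result $\mathcal A_N$. It satisfies the Cayley--Hamilton identity, and has the trace-preserving anti-involution $g^*=\epsilon^{1-n}(g)\,cg^{-1}c$. The image of $G_F$ has boundedly many generators, by \ref{ch:duality}. Hence $\bbT_N$ is a quotient of a fixed ring $\mathcal R=\Lambda_Q\pos{z_1,\dots,z_g}$; see \cite[\S2.3]{NT}. By Shirshov's theorem $\mathcal A_N$ has boundedly many module generators. Put
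\[
\bbT_\infty=\varprojlim_j{\prod}^*\,\bbT_N/\fm^j\,,\qquad
\mathcal A_\infty=\varprojlim_j{\prod}^*\,\mathcal A_N/\fm^j\,.
\]
Let $T$ be the completion of $\bbT_\infty[1/p]$ at $x$, and $\mathcal A=\mathcal A_\infty\otimes T$.

The summand in Lemma~\ref{le:riesz}(1) meets $\cM_\Lambda$ in a finite $\Lambda$-module. Its image in $\cM_\Lambda/\fm_\Lambda^j$ is finite, so it is the ultraproduct of Hecke submodules of bounded length. Consequently, after extending scalars to $S$, the part of this summand belonging to $x$ is a $T$-module.

Every finite dimensional $\mathcal A$-module is de Rham at $p$. Indeed, the $\rho_\phi$ become semistable over a fixed local field, and have fixed Hodge--Tate weights. Modulo each power of $p$, a lattice in the module is a subquotient of a lattice in a sum of these representations. By Liu's theorem \cite{Liu} it is then semistable over that field.

The trace of $\mathcal A$ reduces to that of $\rho_x$, which has two distinct absolutely irreducible constituents. By \cite[Theorem~1.4.4 and Lemma~1.8.2]{BC}, the algebra $\mathcal A$ is a generalized matrix algebra with $*$-stable diagonal blocks $M_{n_i}(T)$. The pairings on the constituents are symmetric, so each block contains a primitive idempotent $e_i=e_i^*$. Put $B=e_1\mathcal Ae_2$ and $b\cdot b'=\tr(bb'^*)$. This product is symmetric, and computing $bb'^*b''$ in two ways gives $(b\cdot b')b''=(b'\cdot b'')b$. So $\widetilde T=T\oplus B$ is a commutative graded local ring. Identifying $e_2\mathcal Ae_1$ with $B$ by $*$, we obtain a representation
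\[
\widetilde\rho\colon\Gamma_F\longrightarrow\GL_n(\widetilde T)\,,
\]
with diagonal blocks over $T$ and off-diagonal blocks in $B$. Its artinian quotients are de Rham at $p$. At $v\in Q$ it is the sum of the characters $\chi_{v,i}$.
\end{chunk}

By a \emph{geometric deformation} of $x$ we mean a pair of deformations of the two blocks of $\rho_x|_{\Gamma_F}$ to an artinian local $E$-algebra. They are required to be unramified outside $\Sigma_0\cup Q$, de Rham at $p$, and conjugate self-dual with multiplier $\epsilon^{1-n}$. The values $\chi_{v,i}(\tau_v)$ make the algebra an $S$-algebra.

\begin{lemma}\label{le:unique}
A geometric deformation is determined, up to isomorphism, by this $S$-algebra structure.
\end{lemma}

\begin{proof}
By induction, assume that two of them agree modulo an ideal of length one. They differ by a class with values in $\fl_x$. It is fixed by $c$, and does not change the $\chi_{v,i}(\tau_v)$. The corresponding extension is a subquotient of the sum of the two deformations, so it is de Rham. Thus the class lies in $\Sel(\fl_x)=0$.
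\end{proof}

\subsection*{Automorphic points}
Call a point $x$ \emph{automorphic} if it is controlled, and $\mult_x(\cM^\kappa)$ is $1$ for $\kappa\in\{G,\kappa_0\}$ and $0$ for all other types. Then Lemma~\ref{le:riesz} gives a summand of $\cM^G_\Lambda[1/p]$ of rank one, on which $\cT$ acts by a homomorphism $\lambda\colon\cT\to\Lambda\subset S$.

\begin{proposition}\label{pr:automorphic}
The point $x_0$ is automorphic, and being automorphic is a stable property. If $x$ is automorphic, then $\lambda$ is the system of eigenvalues of a block diagonal representation $\rho_S$ over $S$, which is universal for geometric deformations of $x$.
\end{proposition}

\begin{proof}
The claim for $x_0$ follows from \ref{ch:families} and Lemma~\ref{le:control}. Let $x$ be automorphic, and let $\lambda'\colon\cT\to\Lambda$ be the homomorphism given by $\cM^{\kappa_0}$. For small $w\in\cO^d$ its specialization $\lambda'_w$ is close to $x$. By Lemma~\ref{le:riesz}(1) it occurs in no $\cM^\kappa$ with $\kappa\ne G,\kappa_0$. Lemma~\ref{le:riesz}(2) and \eqref{eq:identity} give
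\[
n^2\mult_{\lambda'_w}(\cM^G)\ge2n_1n_2>0\,.
\]
Hence $\lambda'_w=\lambda_w$ for all small $w$, and so $\lambda'=\lambda$.

The Galois representations in $\cM^{\kappa_0}$ are reducible. So $\lambda$ kills the $n^2\times n^2$ determinants $\det(\tr\widetilde\rho(\gamma_i\gamma_j))$, for all $\gamma_i\in\Gamma_F$. If $\lambda(B^2)$ were nonzero, then $\mathcal A$ would map onto a matrix algebra of size $n$ over the field of fractions of $S$, and one of these determinants would survive. Thus $\lambda(B^2)=0$, and the diagonal blocks of $\widetilde\rho$ define $\rho_S$. It is universal by Lemma~\ref{le:unique}.

Finally, add a set $Q'$ to the level. By Lemma~\ref{le:control} the point $x$ remains automorphic. Over the artinian quotients of the local ring of $Y(x,Q')$ at $x$, the tautological representation is a geometric deformation, so it is pulled back from $\rho_S$. Its Hecke eigenvalues therefore agree with those given by $\lambda$ in the completed local ring, and hence on a neighbourhood of $x$. By Lemmas~\ref{le:control} and \ref{le:riesz}(1), the points near $x$ are automorphic.
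\end{proof}

\section{Vanishing of Selmer groups}\label{se:main}

Apply Proposition~\ref{pr:move} to the property of being automorphic, and fix the resulting $x$, $Q$ and $\fq$. We write $\cM_N$ for $\cM^G$ at stage $N$, with Iwahori level at $\fq$. Let $M^I$ be the finite free $S$-module given by Lemma~\ref{le:riesz}(1). The Iwahori--Hecke algebra $\mathcal H$ at $\fq$, with coefficients in $E$, acts on it. If $e_{\rm sph}\in\mathcal H$ is the spherical idempotent, then $e_{\rm sph}M^I=Sf$ is free of rank one.

Macdonald's formula \cite{HKP} says that, for $a\in A_\fq$,
\begin{equation}\label{eq:macdonald}
e_{\rm sph}\,af=C\sum_{w\in\mathfrak S_n}w(a\gamma)\,f\,,\qquad
\gamma=\prod_{i<j}\frac{\alpha_i-q\alpha_j}{\alpha_i-\alpha_j}\,,
\end{equation}
where $C\in\bbQ^\times$ and the $\alpha_i$ are suitably numbered. The module $M^I$ is a direct sum over the orderings of the eigenvalues of $\rho_x(\Frob_\fq)$. Choose an ordering at which $\gamma$ vanishes, and let $M$ be its summand. Let $u$ be the unique element $\alpha_i-q\alpha_j$ that vanishes at this ordering, and let $u_0\in S$ be its value on the eigenvalues of $\rho_S(\Frob_\fq)$. By Corollary~\ref{co:generic}(2) and the universality of $\rho_S$,
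\begin{equation}\label{eq:du}
u_0\in\fm_S\smallsetminus\fm_S^2\,.
\end{equation}

\subsection*{Duality and multiplicity one}

\begin{lemma}\label{le:pairing}
The module $M$ has a perfect symmetric pairing for which the Hecke operators are self-adjoint. The projection $m$ of $f$ to $M$ satisfies $\langle m,m\rangle\in u_0S^\times$, and a power of $u$ kills $M/Sm$.
\end{lemma}

\begin{proof}
The automorphism $g\mapsto\overline g$ of $G$ is $g\mapsto{}^tg^{-1}$ at split places. Let $w_0$ be the antidiagonal permutation matrix at the places in $\Sigma_0\cup Q_N\cup\{\fq\}$, and the identity elsewhere. The map $k\mapsto w_0\overline kw_0$ preserves the level and inverts the characters at $\Sigma_0$. On the algebraic coefficient representation let $[\ ,\ ]$ be the symmetric contravariant form, twisted by $w_0$ and scaled to be integral. Summing over double cosets gives a symmetric pairing
\[
(f_1,f_2)=\sum_g\,[f_1(g),f_2(\overline gw_0)]
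\]
on $\cM_N$. It is perfect up to a power of $p$ independent of $N$, and spherical operators are self-adjoint for it.

At a place in $Q_N\cup\{\fq\}$, the adjoint of the double coset operator $T_t$ of a diagonal matrix $t$ is $T_{w_0tw_0}$. The operator $T_{w_0}$ is invertible and self-adjoint, and $T_tT_{w_0}=T_{w_0}T_{w_0tw_0}$ for dominant $t$. So the Bernstein elements, including $\Delta_N$, are self-adjoint for $(f_1,\prod T_{w_0}^{-1}f_2)$, and so is $e_{\rm sph}$. The associated $\cO[\Delta_N]$-valued pairings pass to a limit that is nondegenerate on $\cM_x[1/p]$. The modules $M^I$, $M$ and $Sf$ are cut out by self-adjoint idempotents, so the pairing is perfect on each of them.

In particular $\langle f,f\rangle$ is a unit. Taking for $a$ in \eqref{eq:macdonald} the idempotent of the chosen ordering gives $\langle m,m\rangle=C\gamma\langle f,f\rangle\in u_0S^\times$. Finally, the central element $\prod_{i\ne j}(\alpha_i-q\alpha_j)$ kills every simple $\mathcal H$-module that is not spherical. So it is nilpotent modulo $\mathcal He_{\rm sph}\mathcal H$, and a power of it maps $M^I$ into $\mathcal HSf=A_\fq Sf$. On $M$ it is a unit times $u$.
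\end{proof}

By \eqref{eq:du} the module $M$ is nonzero, so \ref{ch:gma} provides the ring $\widetilde T=T\oplus B$ and the representation $\widetilde\rho$. The action on $Sm$ gives a retraction $T\to S$. It kills $B^2$, as in the proof of Proposition~\ref{pr:automorphic}.

The next proof expresses multiplicity one as an identity, by means of the classical B\'ezoutian, so that it survives patching.

\begin{lemma}\label{le:rank-one}
At each prime of $T$ where $\Omega_{T/S}$ vanishes, the fibre of $M$ has dimension at most one.
\end{lemma}

\begin{proof}
There are $f_1,\dots,f_g$ in the kernel of $\mathcal R\to\bbT_\infty$ whose Jacobian $J=\det(\partial f_i/\partial z_j)$ does not vanish at the given prime. Write $f_i=\lim f_{i,N}$, with $f_{i,N}$ in the kernel of $\mathcal R\to\bbT_N$. Using divided differences, write
\[
f_{i,N}(z)-f_{i,N}(z')=\sum_ja_{ij,N}\,(z_j-z'_j)\,,\qquad\beta_N=\det(a_{ij,N})\,.
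\]
The $\beta_N$ converge to an element $\beta$ that restricts to $J$ on the diagonal. By Cramer's rule, $\beta_N$ kills the $z_j-z'_j$ in $\bbT_N\otimes_{\Lambda_Q}\bbT_N$.

Let $\delta$ be the product of the discriminants of Frobenius at $Q_N$ and at $\fq$. By \ref{ch:families}, the space $\delta\cM_N\otimes\overline\bbQ_p$ is a sum of distinct characters of the Hecke algebra. The element $\beta_N$ kills the tensor product of eigenvectors for two different characters. Hence $(\delta\otimes\delta)\beta_N$ kills all tensors $m_1\otimes m_2-m_2\otimes m_1$ in the localization of $\cM_N\otimes_{\cO[\Delta_N]}\cM_N$. This holds integrally, because that module is $p$-torsion-free.

Pair this identity with elements of the integral summand described in \ref{ch:gma}. Modulo each $\fm_\Lambda^j$ that summand is killed by an open ideal of $\mathcal R$, so $\beta_N$ may be replaced by $\beta$ for almost all $N$. The pairing is perfect on $M$, and $\delta$ is a unit in $T$. We conclude that $\beta$ kills these tensors in $M\otimes_SM$. So $J$ kills them in $M\otimes_TM$, which proves the lemma.
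\end{proof}

\subsection*{The main results}

\begin{proposition}\label{pr:two-blocks}
The integer $r$ in \eqref{eq:r} is zero.
\end{proposition}

\begin{proof}
We check the hypotheses of Theorem~\ref{th:parity}. Diagonalize $\widetilde\rho(\Frob_\fq)$ by a graded change of basis. The matrix $\widetilde\rho(\tau_\fq)$ reduces to the identity, and the entries $\nu_{ij}$ of its logarithm satisfy $(\alpha_i-q\alpha_j)\nu_{ij}=0$. By Proposition~\ref{pr:move}(1) they all vanish, except possibly one entry $\nu\in B$, and $u\nu=0$. In particular the diagonal blocks of $\widetilde\rho$ over $T/B^2$ are unramified at $\fq$, so they are pulled back from $\rho_S$. Since $T$ is topologically generated over $S$ by traces and Frobenius eigenvalues, $S\to T/B^2$ is surjective. It has a retraction, so it is bijective. We are thus in the situation of \ref{ch:algebra}, and Lemmas~\ref{le:pairing} and \ref{le:rank-one} give hypotheses (1) and (2).

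Let $W_S$ be the space of maps from the second block of $\rho_S$ to the first. The upper right block of $\widetilde\rho$ defines a cocycle $b$ on $\Gamma_F$ with values in $W_S\otimes_SB/B^3$. Modulo $\fm_S$ it is $\sum b_jy_j$, and the classes of $b_1,\dots,b_k$ are linearly independent by \cite[Theorem~1.5.5]{BC}. By Shapiro's lemma we view them in $H^1(\fu_x)$. They lie in $H^1_g=H^1_f$ at $\Sigma_0$, and their ramification at $\fq$ is given by the image of $\nu$ in $B/\fm_TB$. As $\dim\Sel(\fu_x)\le r$, hypothesis (4) follows.

It remains to verify (3). Let $\Sigma$ be as in Corollary~\ref{co:generic} and put $\Theta=H^1_\Sigma(\fl_x)$. Each $\theta\in\Theta$ gives a first order geometric deformation, and hence a derivation $\theta\colon S\to E$. Suppose that $\theta_1,\dots,\theta_k\in\Theta$ are such that the functional $\ell(a_1,\dots,a_k)=\sum\theta_j(a_j)$ on $S^k$ kills $K$. We claim that
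\begin{equation}\label{eq:relation}
\sum_j\langle\theta_j\cup b_j,\xi_{x,i}\rangle=0\qquad\text{for all }i\,.
\end{equation}
The cochain $\ell\circ b$ has coboundary $-\sum\theta_j\cup b_j$. So the class $\sum\theta_j\cup b_j$ in $H^2_\Sigma(\fu_x)$ comes from local classes $b'_v\in H^1(\Gamma_v,\fu_x)$, for $v\in\Sigma$. These are obtained by correcting $\ell\circ b$ with the local trivializations of the $\theta_j$. Up to sign, the sum in \eqref{eq:relation} is the sum of the local pairings $\langle b'_v,\xi_{x,i}\rangle$.

Let $v\in\Sigma_0$, and let $S'$ be the square-zero quotient of $S$ whose tangent space is spanned by the $\theta_j$. Over $S'$ the local representation at $v$ is constant, and $b$ is geometric there. So every $E$-linear functional on $(B/B^3)\otimes S'$ takes $b$ into $H^1_f$. A different trivialization changes the result by images of the $b_j$ under local endomorphisms, which also lie in $H^1_f$. Thus $b'_v\in H^1_f$, and it is orthogonal to $\xi_{x,i}$. At $\fq$ the cocycle $\xi_x$ vanishes, and at the other elements of $\Sigma$ the local cohomology is zero. This proves \eqref{eq:relation}.

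By linear algebra, the $i$th linear form in \eqref{eq:relation} on $\Theta^k$ is therefore evaluation at a vector $(X_{i1},\dots,X_{ik})\in K$. That is,
\[
\theta(X_{ij})=\langle\theta\cup b_j,\xi_{x,i}\rangle\qquad\text{for all }\theta\in\Theta\,.
\]
By Corollary~\ref{co:generic}(1) the $X_{ij}$ are linearly independent as forms on $\Theta$. On the other hand $\Theta$ kills $u_0$, since its classes are trivial at $\fq$. Together with \eqref{eq:du} this gives (3), and Theorem~\ref{th:parity} yields $r=0$.
\end{proof}

We now return to the notation of the introduction.

\begin{theorem}\label{th:main}
Let $p$ be any prime and $F$ a CM or totally real field. Let $\pi_1$ and $\pi_2$ be regular algebraic, polarizable, cuspidal automorphic representations over $F$ whose Galois representations $V_1$ and $V_2$ over $\overline\bbQ_p$ are irreducible.
\begin{enumerate}[\quad\rm(1)]
\item If $V_1$ and $V_2$ have the same weight, and share no Hodge--Tate weight at any embedding $F\to\overline\bbQ_p$, then
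\[
H^1_f(F,V_1\otimes V_2^\vee)=0=H^1_f(F,V_2\otimes V_1^\vee(1))\,.
\]
In particular every geometric extension of $V_2$ by $V_1$ splits.
\item If $F$ is an imaginary CM field, then $H^1_f(F^+,\ad V_1)=0$, where $\ad V_1$ is extended to $G_{F^+}$ by the polarization.
\end{enumerate}
\end{theorem}

\begin{proof}
Restriction to a finite extension is injective on all these groups. We first check that the hypotheses behave well under a cyclic extension $F'/F$ of prime degree $l$, with $F'$ an imaginary CM field. If $V_i$ remains irreducible, then the base change of $\pi_i$ is cuspidal. Otherwise $V_i|_{G_{F'}}$ has exactly $l$ irreducible constituents, and $V_i$ is isomorphic to its twist by a nontrivial character of $\Gal(F'/F)$. The same then holds for $\pi_i$, so its base change has $l$ cuspidal summands \cite[Chapter~3, Theorem~4.2]{AC}. The polarization permutes these summands and, by Clozel's purity lemma, preserves their infinitesimal characters. By regularity it fixes each of them. So the irreducible constituents are again attached to polarizable cuspidal representations.

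The multipliers are $\epsilon^{-w}$ times characters of finite order, where $w$ is the weight, and these characters cut out totally real or CM fields. After a solvable base change we may thus assume that $F$ is imaginary and the multipliers on $G_F$ are $\epsilon^{-w}$. Twisting by one algebraic Hecke character then turns $V_1\oplus V_2$ in case (1), and $V_1$ in case (2), into the representation of a parameter. The same applies to any sum of their constituents. By Lemma~\ref{le:regular} the restriction to $G_{F(\zeta_{p^\infty})}$ is multiplicity-free. So, after replacing $F$ by some $F(\zeta_{p^a})$, each irreducible constituent remains irreducible over $F(\zeta_{p^\infty})$.

The groups in question are now sums of groups of two kinds. Those attached to a pair of distinct constituents vanish, by Lemma~\ref{le:base-change}, Proposition~\ref{pr:two-blocks} and \eqref{eq:r}. The polarized adjoint Selmer groups of single constituents, which occur only in (2), vanish by \cite[Theorem~A]{Th}. The statement about extensions follows from the equality $H^1_f=H^1_g$.
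\end{proof}

\begin{corollary}\label{co:examples}
Theorem~\ref{th:main} holds with no assumption of irreducibility when each $\pi_i$ is of one of the following kinds: an algebraic Hecke character; a regular algebraic Hilbert cusp form; a symmetric power of such a form without complex multiplication; or a representation that is essentially square-integrable at some finite place. Moreover $H^1_f(F,\ad^0V)=0$ for the Galois representation $V$ of every regular algebraic Hilbert cusp form over $F$, and every prime $p$.
\end{corollary}

\begin{proof}
Irreducibility is standard in the first three cases, and the symmetric powers are automorphic by \cite{NT2}. In the fourth case the representation is semisimple and its Weil--Deligne representation at the given place is indecomposable. For the last assertion apply Theorem~\ref{th:main}(2) over a quadratic CM extension of $F$ on which $V$ remains irreducible. The polarized adjoint representation then contains $\ad^0V$ as a summand.
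\end{proof}

\begin{remark}
For example, let $f$ and $g$ be newforms of any levels and of weights $k>l\ge2$ of the same parity, with Galois representations of weights $k-1$ and $l-1$. Then $H^1_f(\bbQ,V_f\otimes V_g^\vee((k-l)/2))=0$ for every $p$. The case $k=l$, in which the $L$-value is not critical, lies outside this method, because $V_f\oplus V_g$ is then not regular. We also say nothing about the exact value predicted by the Tamagawa number conjecture.
\end{remark}

\end{document}
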